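\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,cite}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{result*}{Result}

\newcommand{\e}{\mathrm{e}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mc}{\mathscr{M}_c^d}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

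\title{A Brownian particle repelled by its occupation measure\\ is at most diffusive in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the long-time behaviour of a Brownian particle optimally controlled through its occupation measure, for costs which are isotropic, repulsive and of finite range. We prove that in dimension $d\geq80$ the optimal trajectory is at most diffusive, whatever the strength and the range of the repulsion. Its endpoint is sub-Gaussian on the scale $\sqrt T$, the rescaled trajectories are tight, and each coordinate of a limit is a Brownian motion run on an independent clock. No small parameter is involved: we cut the trajectory, unfold and rotate the pieces, and deduce that a projection of it has cut times where it is stretched. Finally, we apply the result to the particle maximizing the volume of its sausage, and extend it to weakly and strictly self-avoiding Gaussian chains. A matching lower bound remains open.\\[3pt]
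\textit{Keywords:} Stochastic optimal control, Occupation measure, Wiener sausage, Self-repelling polymers, Self-avoiding walk, Cut times.\\[3pt]
\textit{MSC2020 AMS classification: 60K35, 82B41, 60J65, 93E20}
\end{abstract}

\section{Introduction}

In this article, we follow over a long time a particle which is rewarded for exploring $\R^d$. Let $B$ be a $d$-dimensional Brownian motion and let $\Mc$ be the set of compactly supported finite measures on $\R^d$. A progressively measurable control $\alpha$ of finite energy produces the trajectory and the occupation measure
\[
X^\alpha_t=\int_0^t\alpha_s\,\dr s+B_t\quad\text{and}\quad\mu^\alpha_t=\int_0^t\delta_{X^\alpha_s}\,\dr s .
\]
Given a cost $g:\Mc\to\R$ and a horizon $T$, one looks for
\begin{equation}\label{control}
J(T)=\inf_\alpha J(T,\alpha),\qquad J(T,\alpha)=\E\Big[g(\mu^\alpha_T)+\frac12\int_0^T|\alpha_s|^2\,\dr s\Big].
\end{equation}
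Béthencourt, Catellier and Tanré \cite{BCT} solved this problem for smooth costs. They showed that the optimal trajectory has the law
\begin{equation}\label{gibbs}
\dr\Q_T=\cZ_T^{-1}\e^{-g(\mu_T)}\,\dr\PP ,
\end{equation}
where $\PP$ is the Wiener measure and $\mu_T$ is the occupation measure of the canonical process $X$. In their main example, $-g$ is the volume of the sausage, and $\Q_T$ arises as a limit of optimal laws. As they observe, it is a self-repelling polymer, a relative of the Edwards model.

The basic question about such a polymer is how far it travels. Universality predicts that a short-range repulsion, however strong, leaves it diffusive when $d\geq5$ and makes it superdiffusive when $d\leq4$. We prove the upper bound in the first prediction, above a dimension which does not depend on the interaction. The precise statement is Theorem~\ref{main}, and its core is the following.

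\begin{result*}
Let $d\geq80$ and let $g$ be isotropic, repulsive and of finite range, in the sense of Assumption~\ref{ass}. There is a constant $C$ such that for all $T\geq1$ and $h\in\R^d$,
\[
\E_{\Q_T}\big[\e^{h\cdot X_T}\big]\leq\e^{C|h|^2T}\quad\text{and}\quad\E_{\Q_T}\Big[\sup_{t\leq T}|X_t|^2\Big]\leq CT .
\]
The processes $(T^{-1/2}X_{Ts})_{s\in[0,1]}$ are tight as $T\to\infty$, and each coordinate of a limit is a Brownian motion composed with an independent continuous clock.
\end{result*}

We now place this result in the literature. Diffusive behaviour of self-repelling Gibbs measures was first established by Brydges and Spencer \cite{BS}, who introduced the lace expansion for the weakly self-avoiding walk in dimension $d\geq5$. Hara and Slade \cite{HS} treated the strictly self-avoiding walk on $\mathbb Z^d$, $d\geq5$. In the continuum, weak repulsion is covered by Avena, Bolthausen and Ritzmann \cite{ABR} for Gaussian chains and by Bolthausen, König and Mukherjee \cite{BKM} for Brownian paths. Approaches which avoid the lace expansion have recently been found by Duminil-Copin and Panis \cite{DP} and by Duminil-Copin, Markar, Panis and Slade \cite{DMPS}. All these methods need a diagram to be small. This is ensured by a weak coupling, by spread-out steps, or by estimates specific to the model. Where they apply, they give information which we do not obtain, lower bounds in particular.

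Much less is known without a small parameter. Duminil-Copin and Hammond \cite{DH} proved that the $n$-step self-avoiding walk on $\mathbb Z^d$, $d\geq2$, travels a distance $o(n)$, and Smirnova \cite{Smi} extended this to a class of self-repelling lattice polymers. The bound was made quantitative by Arikök, Panagiotis, Pischke and Powell \cite{APPP}, who obtain $n/\exp(c\log^*n)$. More can be said in the plane. Lu \cite{Lu} obtains $n\exp(-c\sqrt{\log n})$ on $\mathbb Z^2$. On the hexagonal lattice, Krachun and Panagiotis \cite{KP} obtain $n/\log n$, and the exponent $3/4$ is announced in \cite{OAI}. To our knowledge, our result is the first bound of the predicted order $\sqrt T$ which holds, in a fixed dimension, for repulsions of arbitrary strength, range and profile.

Our main application, in Section~\ref{sec:app}, is the particle of \cite{BCT} whose reward is $\beta$ times the volume of its sausage, for any radius and any $\beta>0$. The exponential growth rate of $\cZ_T$ in this model was studied by van den Berg and Tóth \cite{vdBT} and by van den Berg and Bolthausen \cite{vdBB}. It is of order $\beta^2$ for large $\beta$, which corresponds to a local speed of order $\beta$. In that regime the particle is far from being a perturbation of Brownian motion. We also treat Gaussian chains with an arbitrary non-negative radial pair potential of finite range, hard cores included.

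The proof rests on an alternative. Where the trajectory is compact, it contributes little to the displacement, and we need to know nothing else about it. Where it is stretched, its dimension is small compared with $d$, so that independently rotated pieces miss each other. We use this to show that the stretched parts contain \textit{hinges}, which are times when the past and the future remain separated after two coordinates are forgotten. One of these coordinates can be reflected at each hinge for a bounded price, so it is a sum of terms with random signs. The other carries a pulling force, and isotropy turns the resulting variance bound into an exponential bound.

Several ingredients are borrowed. Unfolding goes back to Hammersley and Welsh \cite{HW}, and the unfolding of zigzags to \cite{DH}. The counting of local modifications is in the spirit of Kesten's pattern theorem \cite{Kes}. Our rotations are pivot moves \cite{MS}, and our chains of overlapping loops resemble the laces of \cite{BS}. Cut times of a projection were used by Bolthausen, Sznitman and Zeitouni \cite{BSZ} for walks in random environment. The random signs recall Wolff's embedding \cite{Wol}, and the last step is the classical Ward identity for the transverse susceptibility.

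Our result falls short of the full prediction in two ways. The threshold $80$ comes from the method and should be $5$. Moreover, we prove no lower bound, so we do not exclude that the limiting clock vanishes for some costs.

\subsection*{Plan of the paper}

Section~\ref{sec:cost} describes the admissible costs, gives a priori estimates and introduces the gluing operation.

Section~\ref{sec:hinge} contains the main estimate, Proposition~\ref{key}: a long stretched part of the trajectory is unlikely to have no hinge.

In Section~\ref{sec:opt}, we represent a coordinate of the optimal trajectory with random signs and prove Theorem~\ref{main}.

Section~\ref{sec:app} treats the sausage and the self-avoiding chains, see Theorems~\ref{sausage} and~\ref{chain}.

\section{Repulsive costs on the space of measures}\label{sec:cost}

We fix the setting in Subsection~\ref{sub:ass}. The next two subsections collect the elementary facts on which the surgery relies.

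\subsection{Assumptions and notation}\label{sub:ass}

\begin{assumption}\label{ass}
The function $g:\Mc\to\R$ is measurable and $g(0)=0$. There are $\rho\geq1$ and $K>0$ such that the following holds for all $\nu,\nu',\eta\in\Mc$.
\begin{enumerate}[label=(\roman*)]
\item The value $g(\nu)$ is unchanged when $\nu$ is moved by an isometry of $\R^d$.
\item $g(\nu)+g(\nu')\leq g(\nu+\nu')\leq g(\nu)$.
\item If $\dist(\supp\nu,\supp\nu')>\rho$, then $g(\nu+\eta+\nu')+g(\eta)=g(\nu+\eta)+g(\eta+\nu')$.
\item If $\diam(\supp\nu)\leq1$, then $g(\nu)\geq-K(1+\nu(\R^d))$.
\end{enumerate}
\end{assumption}

The first inequality in (ii) is the repulsion, and the second says that additional exploration never hurts. The \textit{weight} of a continuous path $\omega$ on a compact interval is $w(\omega)=\exp(-g(\int\delta_{\omega_s}\dr s))$. By (ii), $w\geq1$, and the weight of a path cut into pieces is at most the product of their weights.

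Until Theorem~\ref{main}, we assume that $d\geq80$, that $T$ is a positive integer and that $h\in[0,1]$. We write $\PP^h$ for the law of Brownian motion started at $0$ with drift $he_1$, and we set
\[
\cZ^h_T=\E^h[w(X_{[0,T]})],\qquad\dr\Q=(\cZ_T^h)^{-1}w(X_{[0,T]})\,\dr\PP^h .
\]
By the Cameron-Martin formula, $\Q$ is the measure $\Q_T$ tilted by $\e^{he_1\cdot X_T}$. The positive constants $C$ and $\gamma$ may change from line to line. All constants and error terms depend only on $(d,\rho,K)$.

The \textit{links} of $X$ are the paths $\xi_t=(X_{t-1+s}-X_{t-1})_{s\in[0,1]}$, for $t=1,\dots,T$. Under $\PP^h$ they are independent, and their common law is invariant under the orthogonal maps fixing $e_1$. The measure $\Q$ is invariant when one such map is applied to the whole path. We split the coordinates as
\[
X=(X\cdot e_1,\,x,\,Y)\in\R\times\R\times\R^{d-2},\qquad Y=(y,z)\in\R\times\R^{d-3}.
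\]
Finally, if $\Theta$ is uniform on the unit sphere of $\R^n$ with $2\leq n\leq d$, if $\pi$ is an orthogonal projection of rank $j\geq1$ and if $a\in\R^n$, then for all $\varepsilon>0$,
\begin{equation}\label{sphere}
\mathrm{Prob}(|\pi\Theta|\leq\varepsilon)\leq C\varepsilon^{j}\quad\text{and}\quad\mathrm{Prob}(|\Theta-a|\leq\varepsilon)\leq C\varepsilon^{n-1}.
\end{equation}

\subsection{A priori estimates}

\begin{proposition}\label{apriori}
We have $\E^h[w(\xi_1)^2]\leq C$ and $\cZ^h_{T+k}\leq C^k\cZ^h_T$ for all integers $k\geq0$. Moreover, for all $t\in\{1,\dots,T\}$ and $r\geq0$,
\begin{equation}\label{tail}
\Q(\diam\xi_t\geq r)\leq C\e^{-\gamma r^2}.
\end{equation}
\end{proposition}

\begin{proof}
Given $\xi_1(1)=a$, the link $\xi_1$ has the law of $s\mapsto B_s+s(a-B_1)$. The successive times at which $B$ moves by $1/4$ divide $[0,1]$ into $n$ intervals. If $\tau$ is the first of these times, then $\PP(n>k)\leq\e^q\E[\e^{-q\tau}]^k$ for every $q>0$, so $n$ has all exponential moments. By refining this subdivision, we cut the link into at most $n+2|a-B_1|+1$ parts of diameter at most $1$. Item (iv) then gives
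\[
\E^h[w(\xi_1)^2\mid\xi_1(1)=a]\leq\e^{C(1+|a|)}.
\]
The first claim follows, and so does the second, since $\cZ^h_{T+k}\leq(\cZ^h_1)^k\cZ^h_T$.

Let $p_s$ be the density of $X_s$ under $\PP^h$, and note that $p_1(a)\leq C\e^{-|a|^2/4}p_2(a)$. The supremum of a Brownian bridge has Gaussian tails. Hence, by the Cauchy-Schwarz inequality,
\[
p_1(a)\,\E^h[w(\xi_1)\mathbf 1_{\{\diam\xi_1\geq r\}}\mid\xi_1(1)=a]\leq p_1(a)\,\e^{C(1+|a|)-\gamma(r-|a|)_+^2}\leq C\e^{-\gamma r^2}p_2(a).
\]
Let $\nu$ be the occupation measure of $X$ on $[0,t-1]\cup[t,T]$, and let $F(a)=\E^h[\e^{-g(\nu)}\mid\xi_t(1)=a]$. The first inequality in (ii) gives
\[
\cZ^h_T\,\Q(\diam\xi_t\geq r)\leq C\e^{-\gamma r^2}\int_{\R^d}F(a)p_2(a)\,\dr a .
\]
Now fill the gap with two links instead of one. The second inequality in (ii) shows that the integral is at most $\cZ^h_{T+1}\leq C\cZ^h_T$.
\end{proof}

\subsection{Cutting and gluing paths}

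A link $\xi$ is \textit{straight} if $|\xi(s)-s(\rho+5)e_3|\leq1$ for all $s\in[0,1]$. This has $\PP^h$-probability at least some $p>0$, uniformly in $h\in[0,1]$. A straight link has diameter at most $\rho+7$, raises $y$ by at least $\rho+4$ and moves $z$ by at most $1$. A string of straight links is called a \textit{spacer}.

Integers $0\leq c_1\leq\dots\leq c_m\leq T$, called \textit{cuts}, divide $[0,T]$ into $m+1$ closed \textit{pieces}, some of which may be single points. We denote by $\Pi(X)$ the product of the weights of the restrictions of $X$ to the pieces. Choose an integer $N\geq1$ and, for each piece, an orthogonal map fixing $e_1$. Apply this map to the links of the piece, and insert $N$ new links at each cut. The result is a \textit{glued path} $X'$ of duration $T+mN$. We say that $X'$ is \textit{separated} if the images of any two pieces are at distance greater than $\rho$.

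\begin{proposition}\label{glue}
For fixed cuts and orthogonal maps, gluing is a bijection. If $X$ and the new links are independent and distributed according to $\PP^h$, then $X'$ has law $\PP^h$. If $X'$ is separated, then
\[
w(X)\leq\Pi(X)\leq w(X').
\]
\end{proposition}

\begin{proof}
Only the last inequality needs a comment. By (ii), forgetting the inserted links can only decrease the weight of $X'$. What remains has weight $\Pi(X)$, by (i) and by (iii) with $\eta=0$.
\end{proof}

\section{Hinges of a stretched trajectory}\label{sec:hinge}

In this section, we prove the estimate on which the whole argument depends. After a reduction in Subsection~\ref{sub:reg}, we show in Subsection~\ref{sub:loop} that long loops are unlikely. In Subsection~\ref{sub:create}, we show that hinges are easy to create when there are no such loops.

Unless stated otherwise, times and endpoints of intervals are integers in $[0,T]$. Traces such as $Y([s,t])$ always include the intermediate real times. For any interval $I$, we denote its length by $|I|$ and set
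\[
D(I)=\max_{s,t\in I\cap\mathbb Z}|Y_t-Y_s|,\qquad\osc I=\max_{s,t\in I\cap\mathbb Z}|y_t-y_s| .
\]

\begin{definition}
A time $t\in\{1,\dots,T-1\}$ is a hinge if $\diam\xi_t\leq\rho+7$ and
\[
\dist\big(Y([0,t-1]),Y([t,T])\big)>\rho .
\]
The hinges divide $[0,T]$ into closed intervals, called blocks.
\end{definition}

Fix a time $u$ and a power of two $R$. Let $\mathcal B=\mathcal B(u,R)$ be the event that $u$ is the left endpoint of a block $W=[u,u']$ with $R/2<D(W)\leq R$, and that
\begin{equation}\label{stretched}
D(I)>|I|^{2/5}\quad\text{for every interval }I\ni u\text{ with }|I|\geq R^{5/2}.
\end{equation}
On this event we have $|W|<R^{5/2}$ and $\osc W\leq R$.

\begin{proposition}\label{key}
For all $u$ and $R$, we have $\Q(\mathcal B(u,R))\leq CR^{-3}$.
\end{proposition}

In the rest of the section, we may and do assume that $R$ is large, depending only on $(d,\rho,K)$.

\subsection{Regular trajectories}\label{sub:reg}

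We use the parameters
\[
\kappa=0.08,\qquad\theta=0.32,\qquad\ell=R^\theta,\qquad\lambda(L)=(\log L)^{2/3},\qquad N(L)=2\lceil\lambda(L)\rceil+1 .
\]
A spacer of $N(L)$ links raises $y$ by more than $\rho+2\lambda(L)$, and $(C/p)^{N(L)}=L^{o(1)}$ as $L\to\infty$. We write $L(t)=\max(R,|t-u|^{1/3})$ and $L(s,t)=L(s)\vee L(t)$. A dyadic decomposition gives, for $M\geq R$ and $q>6$,
\begin{equation}\label{pairs}
\sum_{s,t}\big(M\vee L(s,t)\big)^{-q}\leq C_qM^{6-q}.
\end{equation}
The smallest interval containing $u$ and an interval $I$ is denoted by $\langle I\rangle$, and we put $\langle t\rangle=\langle\{t\}\rangle$. Let $\mathcal R$ be the event that $\mathcal B$ and the following conditions hold, where $\gamma_0>0$ is a small constant.
\begin{enumerate}[label=(R\arabic*)]
\item $\osc W\geq\gamma_0R$, and $\osc\langle t\rangle\geq100|t-u|^{1/3}$ whenever $|t-u|\geq R^3$.
\item $|z_t-z_s|\geq L(s,t)^{-\kappa}|y_t-y_s|$ for all $s,t$.
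\item For all $t$, the links adjacent to $t$ have diameter at most $\lambda(L(t))$.
\end{enumerate}
Condition (R1) implies that
\begin{equation}\label{scale}
L(t)\leq\max\big(R,\tfrac1{100}\osc\langle t\rangle\big)\quad\text{for all }t.
\end{equation}

\begin{proposition}\label{regular}
If $\gamma_0$ is small enough, then $\Q(\mathcal B)\leq2\Q(\mathcal R)+2R^{-3}$.
\end{proposition}

\begin{proof}
Apply to $Y$ an independent Haar element of $O(d-2)$. This changes neither $\Q$, nor $\mathcal B$, nor $W$. We fix a path in $\mathcal B$ and use \eqref{sphere}.

A chord realizing $D(W)$ has $y$-component smaller than $\gamma_0R$ in absolute value with probability at most $C\gamma_0\leq1/4$. Let $n\geq R^3$ be a power of two. By \eqref{stretched}, each of the intervals $[u-n,u]$ and $[u,u+n]$, if contained in $[0,T]$, has oscillation smaller than $100(2n)^{1/3}$ with probability at most $Cn^{-1/15}$. Summing over $n$, we see that (R1) fails with probability at most $1/4+o(1)$.

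Condition (R2) fails for a given pair with probability at most $CL(s,t)^{-\kappa(d-3)}$, and $\kappa(d-3)>6$. By \eqref{pairs}, conditions (R1) and (R2) hold together with probability at least $1/2$. Finally, \eqref{tail} shows that (R3) fails with $\Q$-probability at most $R^{-3}$.
\end{proof}

\subsection{Breaking the loops}\label{sub:loop}

\begin{definition}
An interval $I=[s,t]$ is a loop if $\osc I\geq\ell$ and $|z_t-z_s|\leq(R+\osc I)^\kappa$. An interval $I$ is anchored if $\osc\langle I\rangle\leq R+4\osc I$. We denote by $\mathcal L$ the event that there is an anchored loop.
\end{definition}

We would like to cut a loop where $y$ is extremal, and to unfold it there. However, other parts of the path may come back close to the cut. Each such return forms a new loop, which we also cut, and which pays for that cut.

\begin{proposition}\label{loops}
We have $\Q(\mathcal R\cap\mathcal L)\leq CR^{-3}$.
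\end{proposition}

\begin{proof}
\textit{Step 1: a chain of cuts.} Consider a path in $\mathcal R\cap\mathcal L$. Let $I_0=[s_0,t_0]$ be an anchored loop whose oscillation $\Delta$ is maximal. Let $M\geq R$ be the power of two such that $M\leq R+\Delta<2M$, and set $U=[u-M^3,u+M^3]$. Either $M=R$ or $\Delta\geq M/2$, so that $\Delta\geq M^\theta$ in both cases.

Since $\osc\langle I_0\rangle<8M$, we have $I_0\subset U$ by \eqref{scale}. Condition (R2) gives $|y_{t_0}-y_{s_0}|\leq2M^{2\kappa}\leq\Delta/6$. Choose $c_0\in I_0$ maximizing $|y_{c_0}-y_{s_0}|$, and let $\epsilon_0$ be the sign of $y_{c_0}-y_{s_0}$. Then $c_0$ maximizes $\epsilon_0y$ on $I_0$, and $y_{c_0}$ is at distance at least $\Delta/3$ from both $y_{s_0}$ and $y_{t_0}$.

Suppose that $j\geq0$ and that $c_j$ maximizes $\epsilon_jy$ on an interval $I_j$ with right endpoint $t_j$. Let $t_{j+1}$ be the first time $t>c_j$ such that
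\begin{equation}\label{return}
\epsilon_j(y_t-y_{c_j})>0\quad\text{and}\quad|z_t-z_{c_j}|\leq M^\kappa .
\end{equation}
If there is no such time, we stop. Otherwise $t_{j+1}>t_j$. We then set $I_{j+1}=[c_j,t_{j+1}]$ and $\epsilon_{j+1}=-\epsilon_j$, and we choose $c_{j+1}$ maximizing $\epsilon_{j+1}y$ on $I_{j+1}$. As $t_j\in I_{j+1}$,
\[
\epsilon_jy_{c_{j+1}}\leq\epsilon_jy_{t_j}\leq\epsilon_jy_{c_j}<\epsilon_jy_{t_{j+1}} .
\]
Thus the segments with endpoints $y_{c_j}$ and $y_{t_j}$ increase with $j$. In particular, all of them contain $y_{c_0}$, we have $|y_{c_{j+1}}-y_{c_j}|\geq\Delta/3$, and $c_j<c_{j+1}<t_{j+1}$. We perform the same construction backwards in time, starting from $c_0$ and $s_0$. This defines $c_j,\epsilon_j,I_j$ for finitely many $j<0$.

\medskip\noindent
\textit{Step 2: the chain stays in $U$.} We claim that $\osc I_j<2\Delta$ for all $j$. Otherwise, take the first $j$, say positive, such that $\Delta'=\osc I_j\geq2\Delta$. Then $I_j$ is a loop, because $M\leq R+\Delta'$. The values of $y$ on $I_1,\dots,I_j$ are all within $\Delta'$ of $y_{c_0}$. Since $\langle I_j\rangle\subset\langle I_0\rangle\cup I_1\cup\dots\cup I_j$, we get
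\[
\osc\langle I_j\rangle\leq R+4\Delta+2\Delta'\leq R+4\Delta'.
\]
So $I_j$ is anchored, which contradicts the maximality of $\Delta$.

It follows that the interval $E=\langle I_0\rangle\cup\bigcup_jI_j$ satisfies $\osc E\leq R+8\Delta<16M$. Hence $E\subset U$ by \eqref{scale}.

Now let $t\notin U$, and let $I$ be the interval between $t$ and one of the cuts $c_j$. By (R1),
\[
100|t-u|^{1/3}\leq\osc\langle I\rangle\leq16M+\osc I .
\]
Therefore $\osc I\geq84|t-u|^{1/3}>84M$. The interval $I$ is thus anchored and has oscillation greater than $\Delta$, so it is not a loop. This gives
\begin{equation}\label{far}
|z_t-z_{c_j}|\geq|t-u|^{\kappa/3}.
\end{equation}

\medskip\noindent
\textit{Step 3: the price of closing the loops.} We call the collection $(c_j,\epsilon_j,I_j)_j$ a \textit{diagram}. A diagram with $m$ cuts is determined by $2m+1$ times in $U$, the rank of $c_0$ among the cuts, and the sign $\epsilon_0$. For given $M$ and $m$, there are at most $2m(3M^3)^{2m+1}$ diagrams.

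Fix $M$ and a diagram, and cut $[0,T]$ at the times $c_j$. Let $\mathcal C$ be the event that (R3) holds and that, for every $j$ and every time $t$ in a piece adjacent to $c_j$:
\begin{enumerate}[label=(C\arabic*)]
\item if $t\in U$, then $\epsilon_j(y_t-y_{c_j})\leq0$ or $|z_t-z_{c_j}|\geq M^\kappa$;
\item if $t\notin U$, then \eqref{far} holds;
\item if $t=c_{j\pm1}$, then $|z_t-z_{c_j}|\geq M^{\theta-\kappa}/3$.
\end{enumerate}
Let $\mathcal D$ be the event that $|z_{c_0}-z_{s_0}|\geq M^{\theta-\kappa}/3$ and that the increment of $z$ over each $I_j$ has norm at most $2M^\kappa$.

A path which produces this diagram lies in $\mathcal C\cap\mathcal D$. Indeed, for $j>0$, (C1) holds on the piece before $c_j$ because that piece is contained in $I_j$. For $j\geq0$, it holds on the piece after $c_j$ because that piece contains no time satisfying \eqref{return}. The other cases are symmetric. Condition (C2) was proved in Step 2. Both (C3) and the lower bound in $\mathcal D$ follow from (R2).

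Rotate the $z$-increments of each piece by an independent Haar element of $O(d-3)$. This preserves $\PP^h$, $\Pi$ and $\mathcal C$. We claim that, for a fixed path in $\mathcal C$, the rotated path lies in $\mathcal D$ with probability at most $\varepsilon^m$, where
\[
\varepsilon=CM^{-(\theta-2\kappa)(d-4)}\leq CM^{-12.16}.
\]
To see this, first apply one more Haar element to all the pieces before $c_0$. This changes neither the law of the rotations, nor $|z_{c_0}-z_{s_0}|$, nor the conditions on $I_j$ for $j\neq0$. By \eqref{sphere}, the condition on $I_0$ therefore costs a factor $\varepsilon$. Among the conditions on $I_j$ with $j\neq0$, the rotation of the piece $[c_0,c_1]$ only enters the one on $I_1$. That condition costs another factor $\varepsilon$, by (C3) and \eqref{sphere}. We continue with $[c_1,c_2]$ and $I_2$, and so on, and then proceed likewise for $j<0$. This proves the claim. Since $w\leq\Pi$, we obtain
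\begin{equation}\label{closing}
\cZ_T^h\,\Q(\mathcal C\cap\mathcal D)\leq\varepsilon^m\,\E^h[\Pi\mathbf 1_{\mathcal C}].
\end{equation}

\medskip\noindent
\textit{Step 4: gluing.} Keep the random rotations. Multiply the $y$-increments of the piece before $c_j$ by $\epsilon_j$, and those of the piece after $c_j$ by $-\epsilon_j$. These rules agree because the signs alternate. Insert a spacer of $N(M)$ links at each cut. We claim that, for any path in $\mathcal C$ and any spacers, the glued path is separated with probability at least $1/2$.

If it is not separated, then by (R3) there are times $s,t$ in distinct pieces whose images are within distance $\rho+2\lambda(L)$, where $L=M\vee L(s,t)$. This cannot happen when $s,t\in U$, the two pieces meet at a cut $c_j$, and both times satisfy the first alternative in (C1). Indeed, their images then lie below and above the spacer at $c_j$.

In all other cases, the $z$-increment between the images of $s$ and $t$ is a sum of independent terms, one of which is uniform on a sphere of radius at least $L^\kappa$. This follows from (C2) if one of the times is outside $U$, since such a time lies in the first or the last piece. If both times are in $U$, it follows from (C3) when the pieces are not adjacent, and from (C1) when they are. By \eqref{sphere}, the two images are too close with probability at most
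\[
C\big((\rho+2\lambda(L))L^{-\kappa}\big)^{d-4}\leq L^{-6.05},
\]
because $\kappa(d-4)\geq6.08$. The claim now follows from \eqref{pairs}.

By Propositions~\ref{glue} and~\ref{apriori},
\[
\tfrac12\,p^{mN(M)}\,\E^h[\Pi\mathbf 1_{\mathcal C}]\leq\cZ^h_{T+mN(M)}\leq C^{mN(M)}\cZ^h_T .
\]
Together with \eqref{closing}, this gives $\Q(\mathcal C\cap\mathcal D)\leq M^{-12.1m}$. Summing over the diagrams and over the powers of two $M\geq R$, we get
\[
\Q(\mathcal R\cap\mathcal L)\leq\sum_M\sum_{m\geq1}2m(3M^3)^{2m+1}M^{-12.1m}\leq CR^{-3}.\qedhere
\]
\end{proof}

\subsection{Creating hinges}\label{sub:create}

We shall now insert many spacers in the block $W$. To find them again in the glued path, we use the following local notion, which makes sense for any path of integer duration.

\begin{definition}
For a time $t\geq1$, let $t^-$ be the last time before $t-1$ with $\osc[t^-,t-1]\geq\ell$, and let $t^+$ be the first time after $t$ with $\osc[t,t^+]\geq\ell$. We call $t$ a marker if these two times exist, if $\diam\xi_t\leq\rho+7$, and if for some sign $\epsilon$,
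\[
\max\epsilon y([t^-,t-1])+\rho<\min\epsilon y([t,t^+]).
\]
The interval $[t^-,t^+]$ is the span of the marker.
\end{definition}

Being a marker depends only on the links in the span. It is unaffected when $y$ is reflected on all of them.

\begin{proposition}\label{markers}
A given link lies in the span of at most $4\ell+9$ markers.
\end{proposition}

\begin{proof}
Let $t_1<\dots<t_n<\tau$ be markers with the same sign $\epsilon$ whose spans contain $[\tau-1,\tau]$. Since $t_{i+1}-1\in[t_i,t_i^+]$, the numbers $\epsilon y_{t_i-1}$ increase by more than $\rho\geq1$ at each step. The times $t_i-1$ with $i\geq2$ lie in $[t_1,\tau-1]$, whose oscillation is less than $\ell$. Hence $n\leq\ell+2$. The markers after $\tau$ are counted symmetrically. There are two signs, and $\tau$ itself may be a marker.
\end{proof}

\begin{proposition}\label{noloops}
We have $\Q(\mathcal R\setminus\mathcal L)\leq CR^{-3}$.
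\end{proposition}

\begin{proof}
Fix $u'$ with $u<u'<u+R^{5/2}$. Let $\mathcal E$ be the event that $\mathcal R\setminus\mathcal L$ holds with $W=[u,u']$, and that $y_{r'}-y_r\geq\gamma_0R$ for some $r<r'$ in $W$. By (R1) and the symmetry $y\mapsto-y$, it suffices to prove that
\begin{equation}\label{goal}
\Q(\mathcal E)\leq R^{-6+o(1)}.
\end{equation}
We write $\lambda=\lambda(R)$, $N=N(R)$ and $k=150$, and consider a path in $\mathcal E$.

\medskip\noindent
\textit{Step 1: there is no marker in $(u,u')$.} Suppose that $I=[s,t]$ meets $W$ and that $\osc I\geq\ell$. Then $\osc\langle I\rangle\leq R+\osc I$, so $I$ is anchored and cannot be a loop. By \eqref{scale}, we have $|z_t-z_s|>(R+\osc I)^\kappa\geq L(s,t)^\kappa$. Using (R3), we deduce that for all \textit{real} times $s\leq t$,
\begin{equation}\label{apart}
[s,t]\cap W\neq\emptyset\ \text{ and }\ \osc[s,t]\geq\ell\quad\Longrightarrow\quad|z_t-z_s|\geq R^\kappa/2 .
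\end{equation}
Suppose that $t\in(u,u')$ is a marker, and take real times $s\leq t-1$ and $s'\geq t$. If both lie in its span, then $|y_s-y_{s'}|>\rho$. Otherwise $|z_s-z_{s'}|>\rho$ by \eqref{apart}. So $t$ is a hinge, which is impossible in the interior of a block.

\medskip\noindent
\textit{Step 2: zigzags.} Set $r_0=r$, and let $r_{i+1}$ be the first time after $r_i$ at which $y\geq y_{r_i}+\ell$. The increments of $y$ over the links of $W$ are at most $\lambda\leq\ell$. Hence $r_{2n}\leq r'$ for $n=\lfloor\gamma_0R/(4\ell)\rfloor$. The $n$ intervals $[r_{2i-2},r_{2i}]$ have disjoint interiors, and we call them \textit{windows}.

In the window $[a,a']=[r_{2i-2},r_{2i}]$, choose times $c\leq c'$ maximizing $y_c-y_{c'}$ under the constraint $y_{c'}\leq y_{r_{2i-1}}\leq y_c$. The choice $c=c'=r_{2i-1}$ is admissible, so such a pair exists. By maximality, at integer times,
\begin{equation}\label{zigzag}
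y\leq y_c\text{ on }[a,c'],\qquad y\geq y_{c'}\text{ on }[c,a'],\qquad y_c-y_a\geq\ell,\qquad y_{a'}-y_{c'}\geq\ell .
\end{equation}
We call $(c,c')$ the \textit{zigzag} of the window. All choices are made according to a fixed rule.

\medskip\noindent
\textit{Step 3: unfolding.} Select $k$ windows and cut the path at the two times of each of their zigzags. Reflect the $y$-increments on the $k$ pieces $[c,c']$, leave the other pieces as they are, and insert a spacer of $N$ links at each cut.

The glued path $X'$ is separated. Indeed, let $s\leq t$ be real times in distinct pieces, so that $[s,t]$ contains a cut. If $\osc[s,t]\geq\ell$, then by \eqref{apart} the images of $s$ and $t$ are at distance at least $R^\kappa/2-2kN>\rho$. Otherwise, \eqref{zigzag} shows that $[s,t]$ lies in the interior of a selected window. In $X'$, the images of $[a,c]$, $[c,c']$ and $[c',a']$ are stacked in increasing order of $y$, with a spacer between consecutive ones. They overshoot the ends of these spacers by at most $\lambda$. So they are at mutual distance greater than $\rho$.

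Next, if $\xi'_t$ is the middle link of an inserted spacer, then $t$ is a marker of $X'$. Indeed, $[t^-,t^+]$ lies in the image of the window by \eqref{zigzag}. There are $\lceil\lambda\rceil$ straight links on each side of $\xi'_t$. Within that image we thus have $y'\leq y'_{t-1}+2$ before time $t-1$ and $y'\geq y'_t-1$ after time $t$. Moreover $y'_t-y'_{t-1}\geq\rho+4$.

Finally, consider any marker of $X'$ in $(u,u'+2kN)$. If its span contained no inserted link, it would lie in the image of a single piece. The marker would then come from a marker of $X$ in $(u,u')$, which Step 1 excludes. By Proposition~\ref{markers}, $X'$ has at most $2kN(4\ell+9)$ markers in $(u,u'+2kN)$.

\medskip\noindent
\textit{Step 4: counting.} For a list $\mathbf c$ of $2k$ cuts, let $\mathcal E_{\mathbf c}\subset\mathcal E$ be the event that $\mathbf c$ consists of the zigzags of $k$ distinct windows. Let $\mathcal E'_{\mathbf c}$ be the set of paths obtained from $\mathcal E_{\mathbf c}$ in Step 3. Proposition~\ref{glue} gives
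\[
p^{2kN}\cZ_T^h\,\Q(\mathcal E_{\mathbf c})\leq\E^h\big[w(X_{[0,T+2kN]})\mathbf 1_{\mathcal E'_{\mathbf c}}\big].
\]
Each path of $\mathcal E$ belongs to $\binom nk$ of the events $\mathcal E_{\mathbf c}$. On the other hand, $\mathbf c$ is determined by the positions of the middle links of the spacers. By Step 3, a path therefore belongs to at most $(2kN(4\ell+9))^{2k}$ of the sets $\mathcal E'_{\mathbf c}$. We sum over $\mathbf c$ and use Proposition~\ref{apriori}:
\[
\Q(\mathcal E)\leq\binom nk^{-1}\big(2kN(4\ell+9)\big)^{2k}(C/p)^{2kN}=R^{k(3\theta-1)+o(1)} .
\]
Since $k(3\theta-1)=-6$, this is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Combine Propositions~\ref{regular}, \ref{loops} and~\ref{noloops}.
\end{proof}

\begin{remark}
The binding constraints are $\kappa(d-4)>6$, $(\theta-2\kappa)(d-4)>12$ and $3\theta<1$. The interaction only enters through constants and factors $L^{o(1)}$. This is why the threshold on $d$ does not depend on it.
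\end{remark}

\section{The optimal trajectory}\label{sec:opt}

We now return to the control problem. We first select a good set of hinges, and then reflect the coordinate $x$ at these times.

\paragraph{A partition of the time interval.} Proposition~\ref{key} says nothing about the compact parts of the trajectory. We merge the blocks in these parts and bound their size by their duration.

\begin{proposition}\label{partition}
There is a set of hinges, depending only on $Y$ and on the set of all hinges, which divides $[0,T]$ into a family $\mathcal J$ of intervals such that
\[
\E_\Q\Big[\sum_{I\in\mathcal J}\big(\diam x(I)\big)^{9/4}\Big]\leq CT .
\]
\end{proposition}

\begin{proof}
\textit{Step 1.} Say that a block $b$ is \textit{covered} if its left endpoint belongs to an interval $I_b$ with $\max(D(I_b),D(b))^{5/2}\leq|I_b|$. Otherwise, call it \textit{exposed}. If an exposed block starts at $u$ and $R/2<D(b)\leq R$, then $\mathcal B(u,R)$ occurs. By Proposition~\ref{key},
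\[
\E_\Q\Big[\sum_{b\text{ exposed}}D(b)^{5/2}\Big]\leq T\Big(1+C\sum_{j\geq0}2^{-j/2}\Big)\leq CT .
\]

For a covered block $b$, let $\hat I_b$ be the union of the blocks contained in $I_b\cup b$. It is an interval containing $b$, and $D(\hat I_b)^{5/2}\leq6|I_b|$. Select a minimal subfamily of the $\hat I_b$ with the same union. Each block is then contained in at most two selected intervals. If $I_b$ meets the interior of a block, then $\hat I_b$ contains this block or one of its two neighbours. So each link lies in at most six of the selected $I_b$, whose total length is therefore at most $6T$.

Order the selected intervals $\hat I_b$ from left to right, and remove from each one the blocks of its predecessor. Add the blocks which lie in none of them, all of which are exposed. This defines $\mathcal J$, and we have shown that $\E_\Q[\sum_{I\in\mathcal J}D(I)^{5/2}]\leq CT$.

\medskip\noindent
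\textit{Step 2.} For $s<t$, let $H_{s,t}=|x_t-x_s|/|Y_t-Y_s|$. The increments of $(x,Y)$ are isotropic under $\Q$, so \eqref{sphere} gives $\Q(H_{s,t}>r)\leq Cr^{-(d-2)}$. In particular $\E_\Q[H_{s,t}^{135/2}]\leq C$. For $I=[s,s']\in\mathcal J$,
\[
\diam x(I)\leq2D(I)\max_{s<t\leq s'}H_{s,t}+2\max_{s<t\leq s'}\diam\xi_t .
\]
Young's inequality gives $(DH)^{9/4}\leq D^{5/2}+H^{45/2}$. Moreover $H^{45/2}\leq n+n^{-2}H^{135/2}$ for every $n\geq1$, and we use this with $n=t-s$. We obtain
\[
\sum_{I\in\mathcal J}\big(\diam x(I)\big)^{9/4}\leq C\Big(\sum_{I\in\mathcal J}D(I)^{5/2}+T+\sum_{s<t}\frac{H_{s,t}^{135/2}}{(t-s)^2}+\sum_{t=1}^T(\diam\xi_t)^{9/4}\Big).
\]
Each term has expectation at most $CT$, the last one by \eqref{tail}.
\end{proof}

\paragraph{Random signs.} We can now represent $x$ as a random walk with symmetric steps.

\begin{proposition}\label{signs}
One can construct a path $X$ of law $\Q$, a $\sigma$-field $\mathcal G$, and $\mathcal G$-measurable integers $0=\tau_0<\dots<\tau_n=T$ and real numbers $a_1,\dots,a_n$ such that
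\[
x_{\tau_j}-x_{\tau_{j-1}}=\sigma_ja_j ,
\]
where, given $\mathcal G$, the $\sigma_j$ are independent uniform signs. Moreover, the diameters $b_j=\diam x([\tau_{j-1},\tau_j])$ satisfy $\E[\sum_jb_j^{9/4}]\leq CT$.
\end{proposition}

\begin{proof}
Start from a path $X$ of law $\Q$. Let $t_1<\dots<t_m$ be the hinges of Proposition~\ref{partition}, and set $t_{m+1}=T$. The \textit{flip} at $t_j$ changes the sign of the $x$-component of all the links $\xi_t$ with $t>t_j$. For $\eta\in\{0,1\}^m$, let $X^\eta$ be obtained by flipping at each $t_j$ with $\eta_j=1$. Flips are commuting involutions. They preserve $\PP^h$, the path $Y$ and the set of hinges, hence also the times $t_j$. Consequently, if we draw $\eta$ with probability proportional to $w(X^\eta)$ given $X$, then $X^\eta$ again has law $\Q$.

Write $g[s,t]$ for the cost of the occupation measure on $[s,t]$. Applying (iii) at the successive hinges, we get
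\[
g[0,T]=g[0,t_1]+\sum_{j=1}^m\big(g[t_j-1,t_{j+1}]-g[t_j-1,t_j]\big).
\]
Evaluate this identity at $X^\eta$. By (i), the term $g[t_j-1,t_{j+1}]$ depends on $\eta$ only through $\eta_j$. The terms $g[0,t_1]$, $g[t_j-1,t_j]$ and $g[t_j,t_{j+1}]$ do not depend on $\eta$. Furthermore,
\[
g[t_j,t_{j+1}]-C\leq g[t_j-1,t_{j+1}]\leq g[t_j,t_{j+1}].
\]
Here we used (ii) and (iv), the link $\xi_{t_j}$ being covered by a bounded number of sets of diameter~$1$. Thus, given $X$, the $\eta_j$ are independent Bernoulli variables with parameters in $[\delta,1-\delta]$, for a constant $\delta\in(0,1/2)$.

We may therefore draw them as follows. Each $t_j$ is declared \textit{free} with probability $2\delta$, independently. If $t_j$ is free, then $\eta_j$ is uniform. Otherwise it is drawn from the residual Bernoulli law. We finally reflect the whole coordinate $x$ with probability $1/2$, which preserves $\Q$.

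Let $\tau_1,\dots,\tau_{n-1}$ be the free hinges. Let $\mathcal G$ be generated by the initial path, the set of free hinges and the other $\eta_j$. The final path has the announced form. If $[\tau_{j-1},\tau_j]$ consists of $q$ intervals $I\in\mathcal J$, then $b_j^{9/4}\leq q^{5/4}\sum_I(\diam x(I))^{9/4}$. Given the initial path, the number $q$ attached to any fixed $I$ has a uniform exponential tail. The moment bound follows from Proposition~\ref{partition}.
\end{proof}

We are ready for the main theorem, in which $T$ is real and $h$ is a vector.

\begin{theorem}\label{main}
Let $d\geq80$, let $g$ satisfy Assumption~\ref{ass}, and let $\Q_T$ be given by \eqref{gibbs}. There is a constant $C_*$, depending only on $(d,\rho,K)$, such that the following holds.
\begin{enumerate}[label=(\alph*)]
\item For all $T\geq1$ and $h\in\R^d$,
\[
\E_{\Q_T}\big[\e^{h\cdot X_T}\big]\leq\e^{C_*|h|^2T}\quad\text{and}\quad\E_{\Q_T}\Big[\sup_{t\leq T}|X_t|^2\Big]\leq C_*T .
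\]
\item Every sequence $T\to\infty$ has a subsequence along which $(T^{-1/2}X_{Ts})_{s\in[0,1]}$ converges in law under $\Q_T$, for the uniform topology. Each coordinate of the limit has the law of $(\mathsf B_{V_s})_{s\in[0,1]}$. Here $\mathsf B$ is a linear Brownian motion, and $V$ is an independent continuous non-decreasing process with $V_0=0$ and $V_1\leq2C_*$.
\end{enumerate}
\end{theorem}

\begin{proof}
Brownian scaling by the time factor $T/\lceil T\rceil\in(1/2,1]$ replaces $g$ by a cost satisfying Assumption~\ref{ass} with constants $(2\rho,K)$. Our estimates depend only on these constants, so we may assume that $T$ is an integer.

\medskip\noindent
\textit{Step 1: second moments.} By Proposition~\ref{signs}, Doob's inequality and the bound $b_j^2\leq1+b_j^{9/4}$,
\begin{equation}\label{variance}
\E_\Q\Big[\sup_{t\leq T}x_t^2\Big]\leq10\,\E\Big[\sum_jb_j^2\Big]\leq CT ,
\end{equation}
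uniformly over the drifts in $[0,1]$. With zero drift, isotropy gives the second bound in (a).

\medskip\noindent
\textit{Step 2: exponential moments.} Let $\psi(h)=\log\E_{\Q_T}[\e^{h\cdot X_T}]$. We have $\cZ_T\geq1$, and $\E[w(X_{[0,T]})^2]\leq C^T$ by Proposition~\ref{apriori}. The Cauchy-Schwarz inequality gives $\psi(h)\leq(C+|h|^2)T$, which settles the case $|h|\geq1$.

The function $\psi$ is thus finite and smooth. By isotropy, it is of the form $\psi(h)=\phi(|h|)$. Differentiate twice in the direction $e_2$ at the point $re_1$, with $0<r\leq1$. If $\Q$ is the measure with drift $re_1$, then \eqref{variance} yields
\[
\frac{\phi'(r)}{r}=\partial_2^2\psi(re_1)=\mathrm{Var}_\Q(x_T)\leq CT .
\]
Since $\phi(0)=0$, integrating completes the proof of (a).

\medskip\noindent
\textit{Step 3: limit points.} We use Proposition~\ref{signs} with zero drift, and set
\[
\Xi_T=\frac1T\sum_jb_j^{9/4},\qquad V^T_s=\frac1T\sum_{j:\,\tau_j\leq Ts}a_j^2 .
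\]
The variables $\Xi_T$ are bounded in $\mathrm L^1$. Hence $T^{-1/2}\max_jb_j\leq T^{-1/18}\Xi_T^{4/9}$ tends to $0$ in probability. For $s\leq s'$ and any $A>0$, separating the terms with $|a_j|\leq A$ from the others gives
\[
V^T_{s'}-V^T_s\leq A^2\big(s'-s+T^{-1}\big)+A^{-1/4}\Xi_T .
\]
So the processes $V^T$ are tight, and their limits are continuous.

Let $\mathsf B$ be a Brownian motion independent of $\mathcal G$. Set $S_0=0$, and let $S_j$ be the first time from $S_{j-1}$ on at which $|\mathsf B-\mathsf B_{S_{j-1}}|=|a_j|/\sqrt T$. Given $\mathcal G$, the sequence $(\mathsf B_{S_j})_j$ has the law of $(x_{\tau_j}/\sqrt T)_j$. The increments $S_j-S_{j-1}$ are conditionally independent, with mean $a_j^2/T$ and variance at most $a_j^4/T^2$. The sum of these variances is at most $V_1^T\max_jb_j^2/T$, which tends to $0$ in probability. By Kolmogorov's inequality, so does $\max_j|S_j-V^T_{\tau_j/T}|$.

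Therefore, along any subsequence for which $V^T$ converges in law to some $V$, the process $T^{-1/2}x_{T\cdot}$ converges in law to $\mathsf B\circ V$, with $V$ independent of $\mathsf B$. All coordinates have the same law, so the vector process is tight. Finally, (a) and Fatou's lemma give $\E[\e^{r^2V_1/2}]\leq\e^{C_*r^2}$ for all $r$. This forces $V_1\leq2C_*$.
\end{proof}

Integrating (a) against a Gaussian law in $h$, we find $\gamma>0$ such that
\begin{equation}\label{gauss}
\E_{\Q_T}\big[\e^{\gamma|X_T|^2/T}\big]\leq2,\qquad\text{hence}\qquad\Q_T(|X_T|\geq vT)\leq2\e^{-\gamma v^2T}\quad\text{for all }v>0.
\end{equation}
This is sub-ballisticity with a quadratic rate. It also constrains every nearly optimal control in \eqref{control}.

\begin{corollary}\label{nearopt}
Under the assumptions of Theorem~\ref{main}, for all $T\geq1$ and every control $\alpha$,
\[
\E\big[|X^\alpha_T|^2\big]\leq CT\big(1+J(T,\alpha)-J(T)\big).
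\]
\end{corollary}

\begin{proof}
The Boué-Dupuis formula \cite{BD} states that, for a measurable functional $F$ bounded from above,
\[
-\log\E\big[\e^{-F(B)}\big]=\inf_\alpha\E\Big[F(X^\alpha)+\frac12\int_0^T|\alpha_s|^2\,\dr s\Big].
\]
With $F=g(\mu_T)\leq0$, it gives $J(T)=-\log\cZ_T$. With $F=g(\mu_T)-\gamma|X_T|^2/T$, it gives $J(T,\alpha)-\gamma\E[|X_T^\alpha|^2]/T\geq J(T)-\log2$, by \eqref{gauss}.
\end{proof}

\section{Application: the Wiener sausage and self-avoiding chains}\label{sec:app}

We first consider rewards which measure how well the particle covers space. Let $\varphi\geq0$ be a bounded, measurable and radial function, supported in the ball of radius $r$. Let $\Psi:[0,\infty)\to[0,\infty)$ be concave and non-decreasing, with $\Psi(0)=0$. We set
\begin{equation}\label{cover}
g(\nu)=-\int_{\R^d}\Psi\big(\varphi*\nu(a)\big)\,\dr a .
\end{equation}
Three choices are of particular interest.
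\begin{enumerate}[label=(\arabic*)]
\item If $\varphi$ is the indicator of the open ball and $\Psi=\beta\mathbf 1_{(0,\infty)}$, then $-g(\mu_T)$ is $\beta$ times the volume of the sausage of radius $r$. The open and closed sausages have the same volume, by the Lebesgue density theorem.
\item The choice $\Psi(q)=1-\e^{-q}$ gives the smooth approximations used in \cite[Section 5]{BCT}.
\item Take $\Psi(q)=\beta(2Aq-q^2)$ for $q\leq A$, and $\Psi$ constant afterwards. Up to an additive constant, $g(\mu_T)$ is then the mollified Edwards energy, made linear above the density $A$.
\end{enumerate}

\begin{theorem}\label{sausage}
Let $d\geq80$. The conclusions of Theorem~\ref{main} and Corollary~\ref{nearopt} hold for every cost of the form \eqref{cover}. In particular, they hold for the particle maximizing the volume of its sausage, for every radius $r>0$ and every $\beta>0$.
\end{theorem}

\begin{proof}
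We check Assumption~\ref{ass}. Item (i) holds because $\varphi$ is radial. Item (ii) holds because $\Psi$ is subadditive and non-decreasing. If the supports of $\nu$ and $\nu'$ are at distance greater than $\rho=\max(1,2r)$, then at each point one of $\varphi*\nu$ and $\varphi*\nu'$ vanishes. The identity in (iii) then holds pointwise for the integrands. Item (iv) follows from the bound $\Psi(q)\leq\Psi(1)(1+q)$.
\end{proof}

\begin{remark}
In \cite{BCT}, several particles started at the origin share one occupation measure. For two particles, the first path run backwards and followed by the second has law $\Q_{2T}$, up to a translation. So the maximal inequality and the tightness carry over. We do not treat three or more particles.
\end{remark}

In discrete time, a single step can jump over the range of the interaction. The second inequality in Assumption~\ref{ass}(ii) is then unnecessary, and the repulsion may even be infinite. Let $v:[0,\infty)\to[0,\infty]$ be measurable and vanish on $(\rho,\infty)$, with $\rho\geq1$. For an integer $T$, let $\Q_T$ now be the probability measure whose density with respect to $\PP$ is proportional to
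\[
w(X)=\exp\Big(-\sum_{0\leq s<t\leq T}v(|X_t-X_s|)\Big),
\]
where the sum runs over integers. The choice $v=\beta\mathbf 1_{[0,r]}$ gives the weakly self-avoiding Gaussian chain, and $\beta=\infty$ gives the Gaussian chain of hard spheres.

\begin{theorem}\label{chain}
Let $d\geq80$. For every such $v$, the conclusions of Theorem~\ref{main} hold for integer $T$, with a constant $C_*$ depending only on $d$ and $\rho$.
\end{theorem}

\begin{proof}
The Brownian bridges between consecutive integers are independent of $(X_0,\dots,X_T)$ under $\Q_T$. Their largest diameter has second moment at most $C\log(2T)$, so we may ignore them. We repeat the proof with integer times only. A link is now an increment, its diameter is its norm, and a trace is a finite set. We go through the places where Assumption~\ref{ass} or Proposition~\ref{apriori} was used. Isotropy is clear, and $\cZ^h_{T+k}\leq\cZ^h_T$ because $v\geq0$.

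\medskip\noindent
\textit{Gluing.} We drop (R3) and replace $\lambda$ by $0$, so that every spacer has $N=1$ link. Each site of a glued path then belongs to the image of exactly one piece. Thus $w(X)\leq\Pi(X)$ always holds, and $\Pi(X)=w(X')$ when $X'$ is separated. This is Proposition~\ref{glue}.

\medskip\noindent
\textit{Long links.} With one exception, (R3) and \eqref{tail} only served to compare real times with integer times. The exception is Step 2 of Proposition~\ref{noloops}, where we need $|y_t-y_{t-1}|\leq\ell$ on $W$. Suppose that this fails at some $t\in(u,u']$ on the event $\mathcal R\setminus\mathcal L$. Then \eqref{apart} shows that
\[
\dist\big(z([0,t-1]),z([t,T])\big)>\rho .
\]
This last event depends only on $z$. On it, the weight does not depend on the increment $y_t-y_{t-1}$, which is therefore a standard Gaussian variable under $\Q$. The exception has probability at most $2R^{5/2}\e^{-\ell^2/2}\leq CR^{-3}$ and may be discarded.

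\medskip\noindent
\textit{Flips.} A flip at a hinge $t$ moves the sites $X_t,\dots,X_T$ by an isometry, and keeps them at distance greater than $\rho$ from the other sites. It leaves $w$ unchanged, so Proposition~\ref{signs} holds.

\medskip\noindent
\textit{Large forces.} We have $w\leq1$. We also have $\cZ_T\geq p^T$, since a chain of straight links has weight~$1$. Hence $\psi(h)\leq(C+|h|^2)T$, as required in Step 2 of the proof of Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APPP}
E.~Arik\"ok, C.~Panagiotis, N.~Pischke, and T.~Powell.
\newblock Quantitative sub-ballisticity of self-avoiding walk on $\mathbb Z^d$.
\newblock arXiv:2610.40520, 2026.

\bibitem{ABR}
L.~Avena, E.~Bolthausen, and C.~Ritzmann.
\newblock A local CLT for convolution equations with an application to weakly self-avoiding random walks.
\newblock {\em Ann. Probab.}, 44(1):206--234, 2016.

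\bibitem{BCT}
L.~B\'ethencourt, R.~Catellier, and E.~Tanr\'e.
\newblock Brownian particles controlled by their occupation measure.
\newblock arXiv:2404.06960, 2024.

\bibitem{BKM}
E.~Bolthausen, W.~K\"onig, and C.~Mukherjee.
\newblock Self-repellent Brownian bridges in an interacting Bose gas.
\newblock arXiv:2405.08753, 2024.

\bibitem{BSZ}
E.~Bolthausen, A.-S. Sznitman, and O.~Zeitouni.
\newblock Cut points and diffusive random walks in random environment.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 39(3):527--555, 2003.

\bibitem{BD}
M.~Bou\'e and P.~Dupuis.
\newblock A variational representation for certain functionals of Brownian motion.
\newblock {\em Ann. Probab.}, 26(4):1641--1659, 1998.

\bibitem{BS}
D.~Brydges and T.~Spencer.
\newblock Self-avoiding walk in 5 or more dimensions.
\newblock {\em Comm. Math. Phys.}, 97:125--148, 1985.

\bibitem{DH}
H.~Duminil-Copin and A.~Hammond.
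\newblock Self-avoiding walk is sub-ballistic.
\newblock {\em Comm. Math. Phys.}, 324:401--423, 2013.

\bibitem{DMPS}
H.~Duminil-Copin, A.~Markar, R.~Panis, and G.~Slade.
\newblock A random walk approach to high-dimensional critical phenomena.
\newblock arXiv:2605.21438, 2026.

\bibitem{DP}
H.~Duminil-Copin and R.~Panis.
\newblock An alternative approach for the mean-field behaviour of weakly self-avoiding walks in dimensions $d>4$.
\newblock arXiv:2410.03649, 2024.

\bibitem{HW}
J.~M. Hammersley and D.~J.~A. Welsh.
\newblock Further results on the rate of convergence to the connective constant of the hypercubical lattice.
\newblock {\em Quart. J. Math. Oxford Ser. (2)}, 13:108--110, 1962.

\bibitem{HS}
T.~Hara and G.~Slade.
\newblock Self-avoiding walk in five or more dimensions. I. The critical behaviour.
\newblock {\em Comm. Math. Phys.}, 147:101--136, 1992.

\bibitem{Kes}
H.~Kesten.
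\newblock On the number of self-avoiding walks.
\newblock {\em J. Math. Phys.}, 4:960--969, 1963.

\bibitem{KP}
D.~Krachun and C.~Panagiotis.
\newblock Quantitative sub-ballisticity of self-avoiding walk on the hexagonal lattice.
\newblock {\em Ann. Probab.}, 54(3):1109--1125, 2026.

\bibitem{Lu}
Z.~Lu.
\newblock Counting and displacement of square-lattice self-avoiding walks.
\newblock arXiv:2612.12470, 2026.

\bibitem{MS}
N.~Madras and A.~D. Sokal.
\newblock The pivot algorithm: a highly efficient Monte Carlo method for the self-avoiding walk.
\newblock {\em J. Statist. Phys.}, 50:109--186, 1988.

\bibitem{OAI}
OpenAI.
\newblock Mass and covering exponents for fixed-length honeycomb walks.
\newblock Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem{Smi}
D.~Smirnova.
\newblock Sub-ballisticity of self-repelling polymers in $\mathbb Z^d$.
\newblock arXiv:1706.02184, 2017.

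\bibitem{vdBB}
M.~van~den Berg and E.~Bolthausen.
\newblock Asymptotics of the generating function for the volume of the Wiener sausage.
\newblock {\em Probab. Theory Related Fields}, 99(3):389--397, 1994.

\bibitem{vdBT}
M.~van~den Berg and B.~T\'oth.
\newblock Exponential estimates for the Wiener sausage.
\newblock {\em Probab. Theory Related Fields}, 88(2):249--259, 1991.

\bibitem{Wol}
U.~Wolff.
\newblock Collective Monte Carlo updating for spin systems.
\newblock {\em Phys. Rev. Lett.}, 62:361--364, 1989.

\end{thebibliography}

\end{document}
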